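\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\CC}{\mathbb C}
\newcommand{\Af}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fo}{\mathfrak o}

\begin{document}
\title[Finiteness without rigidity]{Finiteness without rigidity for connections of exponential-geometric origin}
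\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Northcott theorem for linear differential equations, with no bound on the degree of the field of definition and no rigidity assumption. In an algebraic family of integrable connections on a fixed variety, the $G$-connections of bounded height and bounded global radius have only finitely many irreducible constituents. A similar result holds for irregular connections of exponential-geometric origin. When the singularities are allowed to move, the Zariski closure of a bounded set of $G$-connections consists of $G$-connections.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $U$ be a dense open subset of the projective line and let $V$ be an irreducible algebraic bundle with connection on $U$. Sabbah \cite{Sab} deduces from the algorithm of Katz, Deligne and Arinkin \cite{Kat96,Ari} that, if $V$ is rigid and quasi-unipotent, then it is of exponential-geometric origin. He also shows that only finitely many such $V$ have a given rank, order of quasi-unipotency and set of exponential factors.

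Most connections of exponential-geometric origin are not rigid. They are scattered in moduli spaces of positive dimension, and one can ask what remains of finiteness. For Fuchsian equations of order two this is Dwork's accessory parameter problem \cite{Dwo90,Beu}. We show that arithmetic bounds can take the place of rigidity, in any rank, in any dimension and with arbitrary irregular singularities. The height is bounded in our statements, but the degree of the field of definition is not.

The finiteness theorems of Deligne \cite{Del} and Litt \cite{Lit21} for local systems of geometric origin assume that the monodromy is defined over a fixed number field or $\ell$-adic field. They would apply to $G$-operators only through the Bombieri--Dwork conjecture (see \cite{Lit26}). The holonomy bounds of Calegari, Dimitrov and Tang \cite{CDT} apply to $G$-functions directly, under a positivity condition on a conformal radius. We need no such condition and no geometric origin. The closest antecedent of our method is the theorem of Bombieri and Zannier \cite{BZ} on totally $p$-adic numbers.

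We fix some conventions. Set $F=\Qb(x_1,\dots,x_n)$ and $\partial_i=\partial/\partial x_i$. A \emph{connection} is a finite-dimensional $F$-vector space $V$ with commuting operators $\nabla_i$ satisfying the Leibniz rule for $\partial_i$. We denote its rank by $r$. A bundle with integrable connection on any smooth connected variety of dimension $n$ gives such an object by pushforward along a generically finite rational map $\pi$ to $\Af^n$. As $V$ is generically a summand of $\pi^*\pi_*V$, nothing is lost for questions of finiteness.

Absolute values are normalized so as to extend the usual ones on $\QQ$. For a place $v$ of a number field $K$ we set $n_v=[K_v:\QQ_v]/[K:\QQ]$. For $y\in K^m$ we set $\|y\|_v=\max(1,|y_1|_v,\dots,|y_m|_v)$ and $h(y)=\sum_vn_v\log\|y\|_v$. A finite place $v$ of $\Qb$ is extended to $F$ by the Gauss norm, with valuation ring $\cO_v$.

A \emph{family with fixed singularities} is a vector bundle on $U\times Y$ with an integrable connection relative to $Y$. Here $U\subset\Af^n$ is dense open and $Y\subset\Af^m$ is a closed subvariety over $\Qb$. Each $y\in Y(\Qb)$ gives a connection $V_y$.

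\subsection*{Rank one}
The connection $d+y\,dx/x$ has $p$-curvature $(y^p-y)/x^p$. Its vanishing is a congruence of degree $p$ on $y$. If $y$ has large degree, this congruence contributes a fixed multiple of $(\log p)/p$ to $h(y)$, and the series $\sum(\log p)/p$ diverges. This is the mechanism of \cite{BZ}. In higher rank the corresponding locus modulo $p$ has positive dimension, so it gives no bound on local degrees. What survives is that it lies on a hypersurface of degree $O(p)$, and that it cannot contain a nontrivial family coming from characteristic zero for infinitely many $p$.

\subsection*{Finiteness}
Let $P=(P_1,\dots,P_n)$ be a tuple of monic polynomials $P_i=\sum_jc_{ij}T^j\in F[T]$. For a prime $p$, consider the operators
\[
Q_i=\sum_jc_{ij}^{\,p}\,\nabla_i^{pj}.
\]

\begin{definition}[Good primes]
A prime $p$ is \emph{good} for $(V,P)$ if the following holds at every place $v\mid p$ of $\Qb$: the $c_{ij}$ lie in $\cO_v$, and $V$ has an $\cO_v$-lattice $\Lambda$, stable under the $\nabla_i$, such that each $Q_i$ has characteristic polynomial $T^r$ on $\Lambda/p\Lambda$. We set
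\[
\delta_P(V)=\sum_{p\text{ not good}}\frac{\log p}{p}.
\]
\end{definition}

For $P_i=T$ this is a condition of nilpotence on the $p$-curvature. In general it is a form of Kontsevich's notion of constant arithmetic support \cite{Kon}. A bound on $\delta_P$ is a weak requirement: if the bad primes divide $N\geq3$, then $\delta_P(V)\leq\log\log N+O(1)$.

\begin{thmalph}[Finiteness]\label{th:A}
Let $(V_y)_{y\in Y}$ be a family with fixed singularities, and fix $P$.
\begin{enumerate}
\item Let $\cS\subset Y(\Qb)$ be a set on which $h(y)$ and $\delta_P(V_y)$ are bounded. Then the $V_y$, for $y$ in the Zariski closure of $\cS$, are all quotients of a single connection. In particular they have only finitely many irreducible constituents up to isomorphism.
\item Assume that $Y$ is an irreducible curve and that the $V_y$ are not all quotients of a single connection. Then there is a constant $C$ such that, for all $y\in Y(\Qb)$,
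\[
[\QQ(y):\QQ]\leq\exp\bigl(C(1+h(y)+\delta_P(V_y))\bigr).
\]
\end{enumerate}
\end{thmalph}

\subsection*{Exponential-geometric origin}
Following \cite{Sab}, with subquotients allowed, we say that $V$ is \emph{of exponential-geometric origin} if it is a subquotient of the generic fibre of some $\mathcal H^af_+(\cO_Z,d+dg)$. Here $Z$ is a smooth quasi-projective variety, $f:Z\to\Af^n$ is a morphism and $g$ is a regular function, all defined over $\Qb$.

\begin{thmalph}[Exponential-geometric origin]\label{th:B}
Let $V$ be of exponential-geometric origin.
\begin{enumerate}
\item There are algebraic functions $\varphi_1,\dots,\varphi_e$ such that, for $P_i=\prod_j(T-\partial_i\varphi_j)$, almost all primes are good for $(V,P)$.
\item Let $n=1$. There is a unique monic polynomial $P_V$ of least degree for which almost all primes are good. Fix a dense open set $U\subset\Af^1$, a rank $r$ and a finite set $\Phi$ of ramified polar parts. If $V$ comes from a bundle of rank $r$ on $U$ whose exponential factors belong to $\Phi$, then $P_V$ lies in a finite set depending only on $(U,r,\Phi)$.
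\end{enumerate}
\end{thmalph}

Theorems \ref{th:A} and \ref{th:B} give the non-rigid counterpart of \cite[Property A]{Sab}.

\begin{corollary}
In a family of bundles with connection on $U\subset\Af^1$, consider the members $V_y$ which are irreducible, of exponential-geometric origin, and have their exponential factors in $\Phi$. For any $H$, those with $h(y)\leq H$ and $\delta_{P_{V_y}}(V_y)\leq H$ form finitely many isomorphism classes.\qed
\end{corollary}

\subsection*{The global radius}
Let $V$ be defined over a number field $K$, and let $A_i^{(\ell)}$ be the matrix of $\nabla_i^\ell$ in a basis. For a finite place $v$ of $K$ set
\[
\rho_v(V)=\max\Bigl(0,\ \max_i\limsup_{\ell\to\infty}\frac1\ell\log\bigl|A_i^{(\ell)}/\ell!\bigr|_v\Bigr),
\qquad
\rho(V)=\sum_{v\nmid\infty}n_v\rho_v(V).
\]
Thus $e^{-\rho_v(V)}$ is the generic radius of convergence, and $\rho(V)$ is Bombieri's global radius. It depends neither on the basis nor on $K$. One calls $V$ a \emph{$G$-connection} if $\rho(V)<\infty$. Connections of geometric origin and minimal equations of $G$-functions are of this kind (see \cite{And,DGS}).

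We now let the singularities move. A \emph{family of systems} on $Y$ is given by matrices $A_i=B_i(x,y)/q(x,y)$, with $B_i$ and $q$ polynomial, which satisfy the integrability condition on $Y$. The connection $V_y$ is defined when the polynomial $q(\cdot,y)$ is not zero.

\begin{thmalph}[The global radius]\label{th:C}
Let $\cS\subset Y(\Qb)$ be a set on which $V_y$ is defined and $h(y)$ and $\rho(V_y)$ are bounded, and let $\overline\cS$ be its Zariski closure.
\begin{enumerate}
\item For a family of systems, every $V_y$ with $y\in\overline\cS(\Qb)$ and $q(\cdot,y)\neq0$ is a $G$-connection. Moreover $\rho(V_y)\leq C(1+h(y))$ with $C$ independent of $y$.
\item For a family with fixed singularities, the $V_y$ with $y\in\overline\cS(\Qb)$ are all quotients of a single connection. They have only finitely many irreducible constituents.
\end{enumerate}
\end{thmalph}

In the situation of (2), the solutions of all the $V_y$ span a finite-dimensional vector space over $\CC(x)$. Theorem \ref{th:C} also gives a converse to Katz's theorem that rigid quasi-unipotent local systems come from geometry, uniformly in the position of the singular points.

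\begin{corollary}\label{cor:converse}
Let $C_1,\dots,C_s\subset\mathfrak{gl}_r(\Qb)$ be conjugacy classes. Assume that no two eigenvalues of a class differ by a nonzero integer and that, for $0<r'<r$, no sum formed with $r'$ eigenvalues from each class is an integer. Assume that the variety of systems
\[
\sum_{j=1}^s\frac{A_j}{x-a_j},\qquad A_j\in C_j,\quad\sum_jA_j=0,\quad a_j\text{ distinct},
\]
is not empty and contains a Zariski dense set on which $h$ and $\rho$ are bounded. Then these systems are rigid.
\end{corollary}

\begin{example}\label{ex:scalar}
Fix a nonzero $q\in\Qb[x]$ and integers $r,D$. Consider the operators
\[
q\,\partial^r+b_1\partial^{r-1}+\dots+b_r,\qquad b_j\in\Qb[x],\quad\deg b_j\leq D,
\]
and let $y$ be the list of coefficients of the $b_j$. Only finitely many of these operators, over all number fields together, have bounded $h$ and $\rho$, or bounded $h$ and $\delta_P$ (Remark \ref{rem:scalar}). This applies to the accessory parameters of any Riemann scheme, for instance to those of the Heun and Lam\'e equations.
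\end{example}

\section{Finiteness}\label{sec:finiteness}
This section contains the proof of Theorem \ref{th:A}.

\subsection{Integral models and a sieve}\label{subsec:models}
Let $Y\subset\Af^m$ be irreducible over $\Qb$, of dimension $d\geq1$. Consider a family of systems $A_i=B_i/q$ on $Y$, with $q$ not identically zero on $\Af^n\times Y$. A family with fixed singularities gives one, by the choice of a basis of its generic fibre. For a suitable $q$, the two meanings of $V_y$ agree whenever $q(\cdot,y)\neq0$.

Let $k$ be a number field over which $Y$, the family and $P$ are defined, and set $\kappa=[k:\QQ]$. After multiplying $q$ and the $B_i$ by a polynomial in $x$, we can assume that $q$, the entries of the $B_i$ and the $qc_{ij}$ lie in $\cO_k[x,y]$. Let $c\geq1$ bound their degrees in $y$. The matrices $B_i^{(\ell)}=q^\ell A_i^{(\ell)}$ satisfy
\[
B_i^{(\ell+1)}=q\,\partial_iB_i^{(\ell)}-\ell(\partial_iq)B_i^{(\ell)}+B_iB_i^{(\ell)}.
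\]
Their entries therefore lie in $\cO_k[x,y]$ and have degree at most $c\ell$ in $y$. If $q(\cdot,y)\neq0$ and $v$ is a finite place, we get
\begin{equation}\label{eq:s}
|A_i^{(\ell)}(\cdot,y)|_v\leq s_v^\ell,\qquad\text{where }s_v=\|y\|_v^c\big/|q(\cdot,y)|_v\geq1.
\end{equation}

Set $\fo=\cO_k[1/N_0]$. Let $R$ be the image of $\fo[y]$ in $k[Y]$, and let $R_\nu$ be the image of the polynomials of degree at most $\nu$. The finitely generated $\fo$-algebra $\bigoplus_\nu R_\nu$ has a geometrically integral generic fibre. We can thus choose $N_0$ so that, for each maximal ideal $\fp$ of $\fo$, its reduction modulo $\fp$ is a domain in which $1\in R_1$ is nonzero. Then
\begin{equation}\label{eq:sat}
R/\fp R\text{ is a domain},\qquad R_\nu\cap\fp^aR=\fp^aR_\nu\quad(a,\nu\geq0).
\end{equation}
We also arrange that each $\fp$ is unramified over $\QQ$, that $q\notin\fp R[x]$ and that the $c_{ij}$ are $\fp$-integral. The letter $p$ denotes the prime below $\fp$. A set of places of $k(y)$ above $\fp$ is called \emph{large} if the sum of their weights $n_v$ is at least $n_\fp/2$.

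The following proposition is proved in the appendix.

\begin{proposition}\label{prop:sieve}
There is a constant $C_Y$ with the following property. Let $\Sigma$ be a nonempty finite set of maximal ideals of $\fo$. For each $\fp\in\Sigma$, let $a_\fp,D_\fp\geq1$ be integers and let $g_\fp\in R_{D_\fp}\smallsetminus\fp R$. Set
\[
w=\sum_{\fp\in\Sigma}\frac{a_\fp\log N\fp}{D_\fp}.
\]
Then there is a nonzero $f\in k[Y]$, of degree at most $C_Y\max D_\fp$, which vanishes at every $y\in Y(\Qb)$ such that
\begin{itemize}
\item[(a)] $C_Y(1+h(y))<w$, and
\item[(b)] for each $\fp\in\Sigma$, the inequality $|g_\fp(y)|_v\leq p^{-a_\fp}\|y\|_v^{D_\fp}$ holds on a large set of places $v\mid\fp$.
\end{itemize}
In particular, if \textup{(b)} holds on a Zariski dense set of points of height at most $H$, then $w\leq C_Y(1+H)$.
\end{proposition}

\subsection{The congruence at a good prime}
By \eqref{eq:sat}, the matrices $A_i$ define a connection over $\operatorname{Frac}(R/\fp R)(x)$, on which the $Q_i$ act linearly. We say that $\fp$ is \emph{nilpotent} if they are all nilpotent there.

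\begin{lemma}\label{lem:lattice}
Let $v\mid p$ be a place of $\Qb$, and let $Q$ be a $\Qb$-linear endomorphism of a finite-dimensional $F$-vector space. Consider the $\cO_v$-lattices $\Lambda$ such that $Q\Lambda\subset\Lambda$ and $Q$ is $\cO_v$-linear on $\Lambda/p\Lambda$. The characteristic polynomial of $Q$ on $\Lambda/p\Lambda$ is the same for all of them.
\end{lemma}

\begin{proof}
The valuation ring $\cO_v$ has the same value group as $\Qb$. Hence two lattices have bases of the form $(u_j)$ and $(z_ju_j)$ with $z_j\in\Qb^*$. Since $Q$ commutes with the $z_j$, its matrices in these two bases are conjugate.
\end{proof}

Set $e_i=\deg P_i$ and $e=\max e_i$.

\begin{lemma}\label{lem:congruence}
Assume that $\fp$ is not nilpotent, and set $D_\fp=cerp$. There is $g_\fp\in R_{D_\fp}\smallsetminus\fp R$ with the following property. If $q(\cdot,y)\neq0$ and $p$ is good for $(V_y,P)$, then
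\[
|g_\fp(y)|_v\leq p^{-1}\|y\|_v^{D_\fp}\qquad\text{for all }v\mid\fp.
\]
\end{lemma}

\begin{proof}
Choose $i$ such that $Q_i$ is not nilpotent modulo $\fp$. The matrix of $Q_i$ is $q^{-pe_i}M$, where
\[
M=\sum_j(q^{e_i-j}c_{ij})^pB_i^{(pj)}
\]
has entries in $R_{cpe_i}[x]$. Write $\det(T-M)=\sum_j\mu_jT^{r-j}$. Some $\mu_j$ with $j\geq1$ is nonzero modulo $\fp$. Let $g_\fp\in R_{cpe_ij}$ be one of its coefficients which is not in $\fp R$.

Let $y$ and $v$ be as in the statement, and choose $\lambda\in\Qb$ with $|\lambda|_v=1/s_v$. We have $\partial_i^p\cO_v\subset p\cO_v$. By the Leibniz formula, the operator
\[
\lambda^{pe_i}Q_i=\sum_jc_{ij}^p\,\lambda^{p(e_i-j)}(\lambda\nabla_i)^{pj}
\]
thus preserves any lattice stable under $\lambda\nabla_i$, and is linear on it modulo $p$. One such lattice comes from the definition of a good prime, and there the characteristic polynomial is $T^r$ modulo $p$. By \eqref{eq:s}, another one is spanned by the given basis. Since $|\lambda/q(\cdot,y)|_v=\|y\|_v^{-c}$, Lemma \ref{lem:lattice} gives $|\mu_j(\cdot,y)|_v\leq p^{-1}\|y\|_v^{cpe_ij}$.
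\end{proof}

\subsection{Families with infinitely many nilpotent primes}
Let $\widetilde Y$ be the normalization of $Y$, and let $\overline Y\supset\widetilde Y$ be the normalization of its projective closure, both over $k$. A prime divisor $\Gamma$ of $\overline Y$ defines an absolute value on $k(Y)$, trivial on $k$. We extend it to $k(Y)(x)$ by the Gauss norm $|\cdot|_\Gamma$. It is trivial on $k(x)$, and the $\partial_i$ do not increase it. Compare the next two statements with Dwork's study of equations with parameters \cite{Dwo90,Dwo99}.

\begin{lemma}\label{lem:poles}
Assume that infinitely many $\fp$ are nilpotent. Let $u$ be a cyclic vector for $\nabla_i$ in the generic fibre of the family, with
\[
\nabla_i^ru+b_1\nabla_i^{r-1}u+\dots+b_ru=0,\qquad b_j\in k(Y)(x).
\]
Then $|b_j|_\Gamma\leq1$ for all $j$ and all $\Gamma$.
\end{lemma}

\begin{proof}
Suppose that $\max_j|b_j|_\Gamma^{1/j}>1$. For almost all $\fp$, the vector $u$ reduces to a cyclic vector modulo $\fp$. By spreading out $\overline Y$ and $\Gamma$, we also find, for almost all $\fp$, a prime divisor of the reduction of $\overline Y$ along which the reductions of the $b_j$ have the same orders as the $b_j$ along $\Gamma$. Choose such a $\fp$ which is nilpotent. We work modulo $\fp$, with the Gauss norm attached to this divisor.

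In a valued extension of $\operatorname{Frac}(R/\fp R)$, take $z$ with $|z|=\max_j|b_j|^{1/j}>1$. The operator $z^{-1}\nabla_i$ preserves the lattice with basis $(z^{-1}\nabla_i)^ju$, $0\leq j<r$. Modulo the maximal ideal it acts linearly, by the companion matrix $\Theta$ of the reduction of $T^r+\sum_jz^{-j}b_jT^{r-j}$. This matrix is not nilpotent. Since $|c_{ij}|\leq1<|z|$, the operator $z^{-pe_i}Q_i$ reduces to $\Theta^{pe_i}$. Hence $Q_i$ is not nilpotent, a contradiction.
\end{proof}

\begin{proposition}\label{prop:quotients}
Assume that the family has fixed singularities and that infinitely many $\fp$ are nilpotent. Then the $V_y$, $y\in Y(\Qb)$, are all quotients of a single connection.
\end{proposition}

\begin{proof}
Fix $\Gamma$. By the cyclic vector lemma and Lemma \ref{lem:poles}, each $\nabla_i$ preserves some lattice over the discrete valuation ring of $|\cdot|_\Gamma$. Its powers are therefore uniformly bounded operators on the generic fibre, and so are the monomials $\nabla_1^{\ell_1}\cdots\nabla_n^{\ell_n}$. Applying these monomials to any lattice and taking the span, we obtain a lattice $\Lambda_\Gamma$ stable under all the $\nabla_i$.

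Since the singularities are fixed, the family defines a vector bundle on the whole of $\widetilde Y\otimes_kk(x)$, stable under the $\nabla_i$. Let $\cE$ be the reflexive coherent sheaf on $\overline Y\otimes_kk(x)$ which extends it and has stalk $\Lambda_\Gamma$ at each component $\Gamma$ of $\overline Y\smallsetminus\widetilde Y$. Its sections are characterized by conditions in codimension one, so it is stable under the $\nabla_i$. These operators are $\cO_{\overline Y}$-linear.

Choose a line bundle $\cL$ on $\overline Y$ such that $\cE\otimes\cL$ is globally generated. Then $W=H^0(\cE\otimes\cL)$ has finite dimension over $k(x)$ and carries the commuting operators $\nabla_i$. Evaluation at a point of $\widetilde Y$ above $y$ is a horizontal surjection $W\otimes_k\Qb\to V_y$.
\end{proof}

\subsection{Proof of Theorem \ref{th:A}}
\begin{proof}[Proof of \textup{(1)}]
It is enough to treat each irreducible component of the closure of $\cS$, and there is nothing to prove for a point. So we can assume that $Y$ is as in \S\ref{subsec:models}, that $\cS$ is dense in $Y$, and that $q(\cdot,y)\neq0$ on $\cS$. Let $H$ bound $h$ and $\delta_P$ on $\cS$. By Proposition \ref{prop:quotients}, we must show that infinitely many $\fp$ are nilpotent.

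Suppose not. Above each prime $p\geq p_0$, for a suitable $p_0$, choose a non-nilpotent $\fp$ and an element $g_\fp$ as in Lemma \ref{lem:congruence}. Let $L$ be a large real number. Partition $\cS$ according to the set of primes in $[p_0,L]$ which are good for $(V_y,P)$. One part is Zariski dense. Let $\Sigma$ be the set of the chosen ideals $\fp$ above its good primes, and take $a_\fp=1$. By Mertens' theorem,
\begin{equation}\label{eq:mertens}
w\geq\frac1{cer}\sum_{\fp\in\Sigma}\frac{\log p}{p}\geq\frac{\log L-H-O(1)}{cer}.
\end{equation}
Proposition \ref{prop:sieve} gives $w\leq C_Y(1+H)$, which is absurd for large $L$.
\end{proof}

\begin{proof}[Proof of \textup{(2)}]
By Proposition \ref{prop:quotients}, only finitely many $\fp$ are nilpotent. We can ignore the finitely many $y$ with $q(\cdot,y)=0$, and assume that $H=h(y)+\delta_P(V_y)$ is finite. Define $\Sigma$ as above from the primes in $[p_0,L]$ which are good for $(V_y,P)$, where $\log L=C'(1+H)$. If the constant $C'$ is large enough, \eqref{eq:mertens} gives $w>C_Y(1+h(y))$. Then $y$ is a zero of a nonzero function on the curve $Y$, defined over $k$ and of degree $O(L)$. Hence $[k(y):k]=O(L)$.
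\end{proof}

\begin{remark}\label{rem:scalar}
In Example \ref{ex:scalar}, a component of positive dimension of the closure of $\cS$ would have a coordinate with a pole along some $\Gamma$. This contradicts Lemma \ref{lem:poles}, so $\cS$ is finite. The same argument applies when $\rho$ is bounded instead of $\delta_P$, because \S\ref{sec:radius} also produces infinitely many nilpotent $\fp$.
\end{remark}

\begin{remark}
The proof of (1) is unchanged if the sum defining $\delta_P$ is restricted to a fixed set of primes on which $\sum(\log p)/p$ diverges, for example a set of positive density.
\end{remark}

\section{Exponential-geometric origin}
We turn to Theorem \ref{th:B}. Let $V$ and $P$ be defined over a number field $K$. Almost all places of $K$ are unramified. By Lemma \ref{lem:lattice}, almost all primes are therefore good for $(V,P)$ if and only if the $Q_i$ are nilpotent on the reduction of $V$ at almost all places of $K$. We then say that $V$ has \emph{type} $P$. This property passes to subquotients and extensions, persists when $P_i$ is replaced by a monic multiple, and can be checked after a finite extension of $F$. If $P_i=\prod_j(T-\partial_i\varphi_j)$ and $\psi_i=\nabla_i^p$ is the $p$-curvature, then
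\[
Q_i\equiv\prod_j\bigl(\psi_i-(\partial_i\varphi_j)^p\bigr)\pmod p.
\]

We use the theorem of Katz \cite{Kat70,Kat72}: for a morphism $f$ of smooth varieties, the restrictions of the modules $\mathcal H^af_+\cO$ to a suitable dense open set are regular connections, whose $p$-curvature is nilpotent at almost all places.

\begin{proof}[Proof of Theorem \ref{th:B}\textup{(1)}]
Start with $X=\Af^n$. We freely replace $X$ by a connected affine variety \'etale over it, and at the end we add to the $\varphi_j$ their conjugates over $F$.

Let $\cN=(f,g)_+\cO_Z$, a complex on $X\times\Af^1$ with coordinate $t$ on the second factor. By the projection formula, $f_+(\cO_Z,d+dg)$ is the cone of $\partial_t+1$ acting on $\cN$. We can assume that the cohomology modules of $\cN$ are vector bundles outside the union of $e\geq1$ disjoint graphs $t=\varphi_j(x)$. Let $\iota$ be the inclusion of this union and $\jmath$ that of its complement. The triangle $\iota_+\iota^!\cN\to\cN\to\jmath_+\jmath^*\cN$ reduces us to connections of two kinds:
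\begin{itemize}
\item[(a)] $(E,\nabla+d\varphi_j)$, where $E$ is a cohomology module of $\iota^!\cN$ on the $j$-th graph;
\item[(b)] the kernel and cokernel of $\partial_t+1$ on $M=\jmath_*E$, where $E$ is a cohomology module of $\jmath^*\cN$.
\end{itemize}
In both cases $E$ is generically regular, with nilpotent $p$-curvature for almost all $p$. In case (b) this is Katz's theorem. In case (a), $\iota_+\iota^!\cN$ is the direct image of the local cohomology of $\cO_Z$ along a closed subset. Stratifying this subset by smooth varieties brings us back to the same theorem. Twisting by $d\varphi_j$ adds $(\partial_i\varphi_j)^p$ to $\psi_i$, so case (a) is settled.

In case (b) the kernel is zero, since $E$ is regular at $t=\infty$. Set $\Delta=\prod_j(t-\varphi_j)$. After shrinking $X$, choose a locally free logarithmic extension $\cL$ of $E$ to $X\times\PP^1$ whose residues along the graphs have no eigenvalue in $\mathbb Z_{\geq0}$. Then $\Lambda=H^0(X\times\Af^1,\cL)$ satisfies $M=\sum_a\partial_t^a\Lambda$. Spread out these data over a ring $\fo=\cO_K[1/N]$, unramified over $\mathbb Z$, so that the graphs remain disjoint. Set
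\[
M_\fo=\sum_{a\geq0}\partial_t^a\Lambda_\fo\subset M,\qquad C_\fo=M_\fo/(\partial_t+1)M_\fo.
\]
By interpolation there is $u_i\in\cO(X_\fo)[t]$ with $u_i(\varphi_j)=\partial_i\varphi_j$ for all $j$. The vector field $\partial_i+u_i\partial_t$ is tangent to the graphs, so it preserves $\Lambda_\fo$. It follows that $M_\fo$ is stable under $t$, $\partial_t$ and the $\partial_i$.

We check that $C_\fo$ is finitely generated over $\cO(X_\fo)$. It is the image of $\Lambda_\fo$, which is filtered by the finitely generated modules $\Lambda_a=H^0(X_\fo\times\PP^1,\cL(a\infty))$. The operator $(\partial_t+1)\circ\Delta$ maps $\Lambda_a$ to $\Lambda_{a+e}$. On the graded pieces it is multiplication by $t^e$, which is bijective for large $a$. So $C_\fo$ is the image of a single $\Lambda_a$, and it is a coherent model of the cokernel.

Now let $p$ be large. The operator
\[
z_i=\prod_j\bigl(\partial_i^p+(\partial_i\varphi_j)^p\partial_t^p\bigr)
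\]
is central modulo $p$. We claim that it is nilpotent on $M_\fo/pM_\fo$. It is enough to show that a power of it kills the image of $\Lambda_\fo$. This can be checked on the complement of all the graphs but the $j$-th one, since these open sets cover $X_\fo\times\Af^1$.

On that set, $\eta=\partial_i+(\partial_i\varphi_j)\partial_t$ is a coordinate vector field for the coordinates $(x,t-\varphi_j)$, and it preserves $\Lambda_\fo$. By the $p$-linearity of the $p$-curvature, $\eta^p$ is congruent modulo $p$ to the $j$-th factor of $z_i$. It is nilpotent on $\Lambda_\fo/p\Lambda_\fo$, because this module embeds in the reduction of $E$. This proves the claim.

Finally $\partial_t$ acts as $-1$ on $C_\fo$. Hence $z_i$ acts on $C_\fo/pC_\fo$ as $\prod_j(\psi_i-(\partial_i\varphi_j)^p)$, which is therefore nilpotent.
\end{proof}

For the second part we need an elementary finiteness statement. We can assume that $0\in\Phi$.

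\begin{lemma}\label{lem:exact}
Consider the algebraic functions $\varphi$ of degree at most $r$ over $\CC(x)$ such that $\varphi'=d\varphi/dx$ has no pole above $U$, and such that the polar parts of all the branches of $\varphi$ at the points of $\PP^1\smallsetminus U$ belong to $\Phi$. Up to additive constants, they are finite in number.
\end{lemma}

\begin{proof}
Such a function has no pole above $U$, and poles of bounded order elsewhere. The minimal polynomials thus lie in a finite-dimensional space. Stratify this space so that, over each stratum, the normalized projective curves form a smooth family in which the ramification points of $x$, the points above $\PP^1\smallsetminus U$ and the poles of $\varphi'$ do not collide and keep their orders. On each stratum the conditions of the lemma are constructible. It is therefore enough to show that $\varphi_s'$ does not depend on $s$ when $\varphi_s$ is a holomorphic one-parameter family of solutions inside a stratum.

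The derivative $\dot\varphi$ with respect to $s$, taken at fixed $x$, is a meromorphic function on the compact curve of $\varphi_s$. Near a point above $U$ we can write $x=a(s)+z^m$ and $\varphi_s=G(z,s)$ with $G$ holomorphic. Then $\dot\varphi=\partial_sG-a'(s)\varphi_s'$ is holomorphic. Near a point above $\PP^1\smallsetminus U$, neither its image in $\PP^1$ nor the polar part of $\varphi_s$ moves, so $\dot\varphi$ is holomorphic there too. Hence $\dot\varphi$ is constant, and $\partial_s\varphi_s'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:B}\textup{(2)}]
The polynomials of $F[T]$ whose operator $Q$ is nilpotent at almost all places form a radical ideal, and $P_V$ is its monic generator. By (1), it is a product of distinct irreducible polynomials whose roots are derivatives of algebraic functions. It is enough to show that there are finitely many possibilities for such a factor $G$.

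Let $\varphi'$ be a root of $G$, and let $S$ be the smooth projective curve with function field $F(\varphi')$. Replacing $\varphi$ by its normalized trace, we can assume that $\varphi\in F(\varphi')$. By the minimality of $P_V$, the operator attached to $G$ is not invertible at infinitely many places. At almost all of them $G$ remains separable and irreducible over $\overline{\mathbb F}_p(x)$. At such a place, the $p$-th powers of all the roots of $G$ are eigenvalues of $\psi$. Hence $\deg G\leq r$. Since $\psi$ is regular on $U$, it also follows that $\varphi'$ has no pole above $U$.

Let $z$ be a local parameter at a point of $S$ above $\PP^1\smallsetminus U$. Suppose that the polar part of $\varphi$ at this point is not an exponential factor of $V$. The pullback of $V$ to $S$, twisted by $-d\varphi$, then has only positive slopes there. For $\theta=z\nabla_{\partial_z}$, a cyclic vector $u$ thus satisfies an equation
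\[
\sum_{j=0}^rb_j\theta^{r-j}u=0,\qquad b_0=1,\qquad|b_r|>|b_j|\quad(j<r),
\]
for the $z$-adic absolute value. These inequalities persist after reduction at almost all places. Choose $\mu>1$ with $|b_r|>|b_j|\mu^{r-j}$ for $j<r$, and give the basis $(\theta^ju)_{j<r}$ the orthogonal norm with $\|\theta^ju\|=\mu^j$. The companion matrix multiplies the norm of every vector by at least $\mu$, while $z\partial_z$ does not increase the absolute value of the coordinates. So $\|\theta\xi\|\geq\mu\|\xi\|$ for all $\xi$, and $\theta^p-\theta$ is injective. But this operator is a nonzero multiple of $\psi-(\varphi')^p$, which is singular at infinitely many places. This is a contradiction.

The function $\varphi$ therefore satisfies the conditions of Lemma \ref{lem:exact}.
\end{proof}

\section{The global radius}\label{sec:radius}
We now prove Theorem \ref{th:C} and Corollary \ref{cor:converse}. We use the effective bound of Dwork and Robba (\cite{DR}; see also \cite[Ch.~IV]{DGS} and \cite[Ch.~IV]{And}). Applied to $\partial_i$, with the other variables regarded as constants, it gives, for a connection of rank $r$,
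\begin{equation}\label{eq:DR}
\bigl|A_i^{(\ell)}/\ell!\bigr|_v\leq\ell^{\,r-1}e^{\ell\rho_v(V)}\max_{0\leq j<r}|A_i^{(j)}|_v\qquad(\ell\geq1).
\end{equation}

\subsection{The radius of the generic member}
As before, we can assume that $Y$ is as in \S\ref{subsec:models}, that $\cS$ is dense in $Y$, and that $q(\cdot,y)\neq0$ on $\cS$. We take $P_i=T$. Let $H$ bound $h$ and $\rho$ on $\cS$. By \eqref{eq:sat}, the $\fp$-adic order defines an absolute value $|\cdot|_\fp$ on $R$, with $|p|_\fp=1/p$, and a Gauss norm on $R[x]$. Set
\[
\rho_\fp=\max\Bigl(0,\ \max_i\limsup_{\ell\to\infty}\frac1\ell\log\bigl|B_i^{(\ell)}/\ell!\bigr|_\fp\Bigr)\leq\frac{\log p}{p-1}.
\]

\begin{proposition}\label{prop:generic}
We have $\sum_\fp n_\fp\rho_\fp\leq4H+4cC_Y(1+H)$.
\end{proposition}

\begin{proof}
Let $\Sigma_0$ be a finite set of ideals $\fp$ with $\rho_\fp>0$. For $y\in\cS$, let $\Sigma(y)$ be the set of $\fp\in\Sigma_0$ such that $\rho_v(V_y)\leq\rho_\fp/2$ on a large set of places $v\mid\fp$. After replacing $\cS$ by a Zariski dense subset, we can assume that $\Sigma(y)=\Sigma$ does not depend on $y$. Each $\fp\in\Sigma_0\smallsetminus\Sigma$ contributes at least $n_\fp\rho_\fp/4$ to $\rho(V_y)$, so
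\[
\sum_{\fp\in\Sigma_0\smallsetminus\Sigma}n_\fp\rho_\fp\leq4H.
\]

Let $\fp\in\Sigma$. For some $i$ and for arbitrarily large $\ell$, an entry of $B_i^{(\ell)}$ has a coefficient $b\in R_{c\ell}$ with $|b/\ell!|_\fp\geq e^{7\ell\rho_\fp/8}$. By \eqref{eq:sat}, a scalar multiple $g_\fp$ of $b$ lies in $R_{c\ell}\smallsetminus\fp R$. At a place $v\mid\fp$ where $\rho_v(V_y)\leq\rho_\fp/2$, the bounds \eqref{eq:s} and \eqref{eq:DR} give, for $\ell\geq r$,
\[
|b(y)/\ell!|_v\leq\ell^{\,r-1}e^{\ell\rho_\fp/2}\,|q(\cdot,y)|_v^\ell\,s_v^{r-1}\leq\ell^{\,r-1}e^{\ell\rho_\fp/2}\|y\|_v^{c\ell}.
\]
Therefore $|g_\fp(y)|_v\leq\ell^{\,r-1}e^{-3\ell\rho_\fp/8}\|y\|_v^{c\ell}$. If $\ell$ is large enough, independently of $y$, condition (b) of Proposition \ref{prop:sieve} thus holds on $\cS$ with
\[
D_\fp=c\ell,\qquad a_\fp=\Bigl\lceil\frac{\ell\rho_\fp}{4\log p}\Bigr\rceil.
\]
With these values $a_\fp\log N\fp/D_\fp\geq n_\fp\rho_\fp/(4c)$. The proposition then gives $\sum_{\fp\in\Sigma}n_\fp\rho_\fp\leq4cC_Y(1+H)$. As $\Sigma_0$ is arbitrary, the result follows.
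\end{proof}

\subsection{Proofs of Theorem \ref{th:C} and Corollary \ref{cor:converse}}
\begin{proof}[Proof of Theorem \ref{th:C}\textup{(1)}]
Let $y\in Y(\Qb)$ with $q(\cdot,y)\neq0$. For $v\mid\fp$, \eqref{eq:sat} gives $|B_i^{(\ell)}(\cdot,y)|_v\leq|B_i^{(\ell)}|_\fp\|y\|_v^{c\ell}$, so $\rho_v(V_y)\leq\rho_\fp+\log s_v$. At every finite place, and in particular above $N_0$, \eqref{eq:s} gives
\begin{equation}\label{eq:trivial}
\rho_v(V_y)\leq\frac{\log p}{p-1}+\log s_v.
\end{equation}
The product formula for a nonzero coefficient of $q(\cdot,y)$ yields
\begin{equation}\label{eq:sums}
\sum_{v\nmid\infty}n_v\log s_v\leq c\,h(y)+O(1).
\end{equation}
Hence $\rho(V_y)\leq\sum_\fp n_\fp\rho_\fp+c\,h(y)+O(1)$, and the series converges by Proposition \ref{prop:generic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:C}\textup{(2)}]
If $\fp$ is not nilpotent, then for some $i$ we have $|B_i^{(p\ell)}|_\fp=1$ for all $\ell$, so $\rho_\fp=(\log p)/(p-1)$. The series $\sum_\fp n_\fp(\log p)/(p-1)$ diverges. Proposition \ref{prop:generic} therefore shows that infinitely many $\fp$ are nilpotent, and Proposition \ref{prop:quotients} applies.
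\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:converse}]
Let $Z$ be the variety of tuples $(A_j)\in\prod C_j$ with sum zero. By the Fuchs relation, all the systems are irreducible. So $Z$ is smooth of dimension $\sum\dim C_j-(r^2-1)$, and $\mathrm{PGL}_r$ acts freely on it.

Fix distinct algebraic points $a_j$. By Theorem \ref{th:C}(1), we have $\rho\leq C(1+h)$ on the closure of $Z$ in the space of tuples of matrices. This closure contains a Zariski dense set of bounded height: take the preimage, under a Noether normalization, of the points whose coordinates are roots of unity. By Theorem \ref{th:C}(2), the systems with poles at the $a_j$ form finitely many isomorphism classes.

No two eigenvalues of a class $C_j$ differ by a nonzero integer. An isomorphism between two of these systems thus has no pole at the $a_j$, and it is a constant matrix. So $Z$ consists of finitely many orbits and $\dim Z=r^2-1$. The rigidity index $2r^2-\sum\dim C_j$ is then equal to $2$.
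\end{proof}

\subsection{Final remarks on the hypotheses}
By \eqref{eq:trivial} and \eqref{eq:sums}, a bound on $\rho$ follows from bounds on $h$ and on $\sum(\log p)/p$, the sum being taken over the primes above which some $\rho_v$ is nonzero. Theorem \ref{th:C}(2) thus applies to the connections of bounded height whose generic radius of convergence is $1$ outside a fixed finite set of primes.

The bound on the height cannot be removed from Theorem \ref{th:A}, as the connections $d+dx/(\ell x)$ with $\ell$ prime show. Nor can $P$ be left free, as is seen from $d+\zeta\,dx$ with $\zeta$ a root of unity. We do not know whether the bound on the height can be removed from Theorem \ref{th:C}(2). In particular we do not settle Dwork's problem for accessory parameters of unbounded height. The Bombieri--Dwork conjecture also suggests that the subvarieties found in Theorem \ref{th:C}(1) are isomonodromic up to semisimplification, and our method does not prove this.

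\appendix
\section*{Appendix: proof of Proposition \ref{prop:sieve}}

Let $N(\nu)$ be the rank of $R_\nu$. We have $N(\nu)\leq(\nu+1)^m$, and $N(\nu)$ is a polynomial of degree $d$ for large $\nu$. Set $\varepsilon=1/(16d\kappa)$. Choose an integer $C_1\geq2/\varepsilon$ such that
\[
N(\nu)-N(\nu-\lfloor\varepsilon\nu\rfloor)\leq2d\varepsilon N(\nu)\qquad\text{for }\nu\geq C_1.
\]
Take $\nu=C_1\max D_\fp$ and $j_\fp=\lfloor\varepsilon\nu/D_\fp\rfloor$. Then
\[
\frac{\varepsilon\nu}{2D_\fp}\leq j_\fp\leq\frac{\varepsilon\nu}{D_\fp}.
\]

For $\fp\in\Sigma$ consider the subgroup
\[
I_\fp=\fp^{a_\fp j_\fp}R_\nu+g_\fp^{\,j_\fp}R_{\nu-j_\fp D_\fp}\subset R_\nu.
\]
By \eqref{eq:sat}, multiplication by $g_\fp^{\,j_\fp}$ from $R_{\nu-j_\fp D_\fp}$ to $R_\nu$ is injective modulo $\fp$. By Nakayama's lemma, the $\fo/\fp^{a_\fp j_\fp}$-module $R_\nu/I_\fp$ is then generated by $N(\nu)-N(\nu-j_\fp D_\fp)$ elements. The index $J$ of $\bigcap_\fp I_\fp$ in $R_\nu$ therefore satisfies
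\[
\log J\leq2d\varepsilon N(\nu)\sum_{\fp\in\Sigma}a_\fp j_\fp\log N\fp\leq2d\varepsilon^2\nu w\,N(\nu).
\]

Choose $N(\nu)$ monomials of degree at most $\nu$ which are linearly independent in $k[Y]$, and set $B=\lfloor J^{1/N(\nu)}\rfloor$. There are more than $J$ combinations of these monomials with coefficients in $\{0,\dots,B\}$. So two of them differ by a nonzero element $f$ of $\bigcap_\fp I_\fp$. Its coefficients are integers of absolute value at most $B$, and $\log B\leq2d\varepsilon^2\nu w$.

Let $y$ satisfy (b), and suppose that $f(y)\neq0$. The quotient $|f(y)|_v/\|y\|_v^\nu$ is at most
\begin{itemize}
\item $BN(\nu)$ at the archimedean places,
\item $1$ at all the finite places,
\item $p^{-a_\fp j_\fp}$ at the places $v\mid\fp$ given by (b), because $f\in I_\fp$.
\end{itemize}
We have $n_\fp\log p=(\log N\fp)/\kappa$. The product formula in $k(y)$ therefore gives
\begin{align*}
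0&\leq\nu h(y)+\log\bigl(BN(\nu)\bigr)-\frac1{2\kappa}\sum_{\fp\in\Sigma}a_\fp j_\fp\log N\fp\\
&\leq\nu\Bigl(h(y)+m+2d\varepsilon^2w-\frac{\varepsilon w}{4\kappa}\Bigr)
=\nu\Bigl(h(y)+m-\frac{w}{128d\kappa^2}\Bigr).
\end{align*}
With $C_Y=\max(C_1,128d\kappa^2m)$, this contradicts (a).\qed

\begin{thebibliography}{Dwo99}
\bibitem[And]{And} Y.~Andr\'e, \emph{$G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.
\bibitem[Ari]{Ari} D.~Arinkin, Rigid irregular connections on $\PP^1$, \emph{Compos. Math.} 146 (2010).
\bibitem[Beu]{Beu} F.~Beukers, On Dwork's accessory parameter problem, \emph{Math. Z.} 241 (2002).
\bibitem[BZ]{BZ} E.~Bombieri and U.~Zannier, A note on heights in certain infinite extensions of $\QQ$, \emph{Rend. Mat. Acc. Lincei} 12 (2001), 5--14.
\bibitem[CDT]{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang, The linear independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$, arXiv:2408.15403.
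\bibitem[Del]{Del} P.~Deligne, Un th\'eor\`eme de finitude pour la monodromie, in \emph{Discrete groups in geometry and analysis}, Progr. Math. 67, Birkh\"auser, 1987.
\bibitem[Dwo90]{Dwo90} B.~Dwork, Differential operators with nilpotent $p$-curvature, \emph{Amer. J. Math.} 112 (1990).
\bibitem[Dwo99]{Dwo99} B.~Dwork, On systems of ordinary differential equations with transcendental parameters, \emph{J. Differential Equations} 156 (1999), 18--25.
\bibitem[DGS]{DGS} B.~Dwork, G.~Gerotto and F.~Sullivan, \emph{An introduction to $G$-functions}, Ann. of Math. Stud. 133, Princeton University Press, 1994.
\bibitem[DR]{DR} B.~Dwork and P.~Robba, Effective $p$-adic bounds for solutions of homogeneous linear differential equations, \emph{Trans. Amer. Math. Soc.} 259 (1980).
\bibitem[Kat70]{Kat70} N.~Katz, Nilpotent connections and the monodromy theorem: applications of a result of Turrittin, \emph{Publ. Math. IH\'ES} 39 (1970).
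\bibitem[Kat72]{Kat72} N.~Katz, Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration), \emph{Invent. Math.} 18 (1972).
\bibitem[Kat96]{Kat96} N.~Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139, Princeton University Press, 1996.
\bibitem[Kon]{Kon} M.~Kontsevich, Holonomic $\mathcal D$-modules and positive characteristic, \emph{Jpn. J. Math.} 4 (2009); arXiv:1010.2908.
\bibitem[Lit21]{Lit21} D.~Litt, Arithmetic representations of fundamental groups II: finiteness, \emph{Duke Math. J.} 170 (2021).
\bibitem[Lit26]{Lit26} D.~Litt, Irrationality and differential equations: the work of Calegari, Dimitrov, and Tang, arXiv:2611.31507.
\bibitem[Sab]{Sab} C.~Sabbah, Remarks on rigid irreducible meromorphic connections on the projective line, arXiv preprint, December 2022.
\end{thebibliography}
\end{document}
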